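\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=30mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\defn}[1]{\emph{#1}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\GG}{\mathcal{G}}
\DeclareMathOperator{\Forb}{Forb}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Universality for Forbidden Subgraphs is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{05C63 infinite graphs, 03D35 undecidability, 03C15 countable structures}

\begin{abstract}
Cherlin, Shelah and Shi (1999) asked whether there is an algorithm that, given a finite set $\FF$ of finite connected graphs, decides whether there is a universal countable $\FF$-free graph (that is, a countable graph with no subgraph in $\FF$ that contains every other such graph). We show that there is no such algorithm. In fact the problem is $\Pi^1_1$-complete, whether the universal graph is required to contain the other graphs as subgraphs or as induced subgraphs. This remains true when all but one of the forbidden graphs are fixed in advance.

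The construction yields a finite set $\FF$ for which a universal graph exists but no computable one does, and a finite set $\FF$ for which a universal graph exists if and only if ZFC is consistent.

We also show that the universality problem for arbitrary relational structures reduces to the problem for uncoloured graphs, which answers a question of Cherlin and Shi (2001).
\end{abstract}

\maketitle

\tableofcontents

\setlength{\parindent}{0cm}
\setlength{\parskip}{1.4ex}

\section{Introduction}
\label{Intro}

A graph\footnote{All graphs are simple, and all graphs and structures are countable, meaning finite or countably infinite.} $G$ \defn{contains} a graph $H$ if some subgraph of $G$ is isomorphic to $H$. A member $U$ of a class $\GG$ is \defn{universal} for $\GG$ if it contains every member of $\GG$, and is \defn{strongly universal} if it contains every member as an induced subgraph. The class of all graphs has a strongly universal member~\cite{Rado64}, and so does the class of graphs with no $K_t$ subgraph~\cite{Henson71}. In contrast, Pach~\cite{Pach81}, answering a question of Ulam, showed that there is no universal planar graph. Huynh, Mohar, \v{S}\'amal, Thomassen and Wood~\cite{HMSTW} strengthened this by finding an infinite complete minor in every graph that contains all planar graphs. They also gave explicit universal graphs for several classes, and ruled them out for several others.

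These results are instances of the basic question of the subject: which classes have a universal graph? The question has been studied most intensively for classes defined by finitely many forbidden subgraphs; see \cite[Section~1.4]{HMSTW} and Section~\ref{Related}. This paper determines exactly how hard it is for those classes.

\subsection{The Decision Problem}

For a set $\FF$ of graphs, a graph is \defn{$\FF$-free} if it contains no member of $\FF$. Let $\Forb(\FF)$ be the class of $\FF$-free graphs. As is customary, the members of $\FF$ are taken to be finite and connected, so that $\Forb(\FF)$ is closed under disjoint unions. Cherlin, Shelah and Shi~\cite{CSS99} raised the following question, which is discussed further in \cite{CS01,CS07,Cherlin11,CS16}.

\smallskip
\emph{Is there an algorithm that, given a finite set $\FF$ of finite connected graphs, decides whether $\Forb(\FF)$ has a (strongly) universal graph?}

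\smallskip
To the best of our knowledge this question has remained open, for both kinds of universality. Our main result answers it.

\begin{thm}
\label{Main}
It is undecidable, given a finite set $\FF$ of finite connected graphs,
\begin{enumerate}[(a)]
\item whether $\Forb(\FF)$ has a universal graph, and
\item whether $\Forb(\FF)$ has a strongly universal graph.
\end{enumerate}
More precisely, both problems are $\Pi^1_1$-complete. Moreover, there is a fixed finite set $\FF_0$ such that both problems are $\Pi^1_1$-complete on inputs of the form $\FF_0\cup\{X\}$.
\end{thm}

The class $\Pi^1_1$ is defined in Section~\ref{Computability}. A $\Pi^1_1$-complete problem is much harder than the halting problem, since it cannot be defined by any formula of first-order arithmetic. So Theorem~\ref{Main} also rules out every characterisation by a statement that applies decidable tests to finite objects, however many quantifiers over finite objects it uses.

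\subsection{Coding Binary Trees}

A \defn{binary tree} is a set $T$ of finite binary strings that is closed under taking prefixes. A \defn{branch} of $T$ is an infinite binary sequence all of whose finite prefixes are in $T$. A sequence $T_1,T_2,\dots$ of binary trees is \defn{computable} if some algorithm decides, given $e$ and $\sigma$, whether $\sigma\in T_e$. The hardness in Theorem~\ref{Main} comes from the following result, proved in Section~\ref{Forcing}.

\begin{thm}
\label{Trees}
For every computable sequence $T_1,T_2,\dots$ of binary trees, there is a finite set $\FF_0$ of finite connected graphs and a computable sequence $X_1,X_2,\dots$ of finite connected graphs, such that for each $e\in\NN$:
\begin{enumerate}[(a)]
\item if $T_e$ has countably many branches, then $\Forb(\FF_0\cup\{X_e\})$ has a strongly universal graph;
\item if $T_e$ has uncountably many branches, then $\Forb(\FF_0\cup\{X_e\})$ has no universal graph.
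\end{enumerate}
\end{thm}

Here is the main idea. Forbidding subgraphs never forces an edge to be present. So if a graph records a computation, then the class also includes every damaged copy of that record, and the damaged copies must not obstruct universality. We therefore allow incorrect steps, and forbid a configuration from having two \emph{correct} outgoing steps. An embedding of a correct computation is then determined by where it starts, whereas incorrect steps can be supplied in abundance. We use counter machines, so that the memory is a plain directed path and a damaged memory has only countably many possible shapes. The only remaining obstruction to universality is an uncountable family of correct computations with a common start.

The construction has two further consequences. A graph is \defn{computable} if its vertex-set is $\NN$ and adjacency is decidable.

\begin{cor}
\label{Consequences}
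There are finite sets $\FF$ and $\FF'$ of finite connected graphs such that:
\begin{enumerate}[(a)]
\item $\Forb(\FF)$ has a strongly universal graph, but no computable universal graph;
\item $\Forb(\FF')$ has a universal graph if and only if ZFC is consistent.
\end{enumerate}
\end{cor}

Part (a) shows that explicit constructions of universal graphs, such as those in \cite{HMSTW}, are not always available.

\subsection{Structures and Obstructions}

The proof of Theorem~\ref{Trees} is carried out with coloured arcs, and then translated into graphs. Cherlin and Shi~\cite{CS01} reduced the universality problem for relational structures to the problem for graphs whose vertices have two colours, and asked whether the colours can be removed. In Section~\ref{Reduction} we show that they can.

\begin{thm}
\label{Structures}
Given a finite set $\CC$ of finite connected relational structures, one can compute finite sets $\FF$ and $\FF'$ of finite connected graphs such that:
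\begin{enumerate}[(a)]
\item there is a universal $\CC$-free structure if and only if $\Forb(\FF)$ has a universal graph;
\item there is a strongly universal $\CC$-free structure if and only if $\Forb(\FF')$ has a universal graph.
\end{enumerate}
For each of $\Forb(\FF)$ and $\Forb(\FF')$, if there is a universal graph then there is a strongly universal graph.
\end{thm}

The matching upper bound in Theorem~\ref{Main} is proved in Section~\ref{Characterisation}. There we show that whenever $\Forb(\FF)$ has no universal graph, this is witnessed by an infinite binary scheme of mutually incompatible finite graphs (Theorem~\ref{Splitting}).

\subsection{Related work}
\label{Related}

Komj\'ath, Mekler and Pach~\cite{KMP88} constructed universal graphs for a forbidden path, and for the set of odd cycles up to a given length. Cherlin and Shi~\cite{CS96} showed that no other finite set of cycles admits a universal graph. F\"uredi and Komj\'ath~\cite{FK97} showed that if $X$ is 2-connected and not complete, then there is no universal $X$-free graph. Komj\'ath~\cite{Komjath99} constructed a universal graph for the forbidden bowtie. For a single forbidden tree, there is a universal graph exactly when the tree is a path or a path with one pendant edge added~\cite{KMP88,CT07,CS07}. Cherlin and Shelah~\cite{CS16} have made further progress towards a classification for one forbidden graph.

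The general theory is due to Cherlin, Shelah and Shi~\cite{CSS99}. They characterised strong universality by the countability of certain spaces of types. They also showed that a strongly universal graph exists whenever an associated algebraic closure operator is locally finite. Theorem~\ref{Splitting} is a combinatorial form of their criterion that also covers subgraph containment, and its proof follows standard model-theoretic lines. The classes in Theorem~\ref{Trees} have infinite algebraic closures, and our task is to control how many such closures there are.

The closest previous result to Theorem~\ref{Main} concerns forbidden \emph{induced} subgraphs. For these, Cherlin~\cite{Cherlin11} proved that universality is undecidable by a reduction from tiling problems. Braunfeld~\cite{Braunfeld19} proved that the joint embedding property is undecidable in the same setting. Forbidden induced subgraphs can force edges to be present, which is the feature that we lack.

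A different direction is to allow the host graph to lie outside the class, and ask how simple it can be. This is the main theme of \cite{HMSTW}. Lehner~\cite{Lehner23} characterised the classes that have a locally finite host.

\section{Preliminaries}
\label{Preliminaries}

This section fixes notation for structures (Section~\ref{Definitions}), recalls what we need about $\Pi^1_1$ sets (Section~\ref{Computability}), and introduces counter machines (Section~\ref{Machines}).

\subsection{Definitions}
\label{Definitions}

Let $\NN:=\{1,2,\dots\}$, $\NN_0:=\NN\cup\{0\}$ and $[n]:=\{1,\dots,n\}$. An \defn{$m$-clique} is a set of $m$ pairwise adjacent vertices.

A \defn{signature} is a non-empty finite set of symbols, each with an \defn{arity} in $\NN$. A \defn{structure} $M$ consists of a countable set $V(M)$ of \defn{elements} and a set of \defn{tuples} $R(a_1,\dots,a_r)$, where $R$ is a symbol of arity $r$ and $a_1,\dots,a_r\in V(M)$. A tuple $R(a,b)$ is also called an \defn{$R$-arc}, with \defn{tail} $a$ and \defn{head} $b$. A structure is \defn{connected} if joining every two elements that occur in a common tuple gives a connected graph.

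An \defn{embedding} of one structure in another is an injective map on elements that takes tuples to tuples. It is \defn{induced} if it also takes non-tuples to non-tuples. The terms `contains', `$\CC$-free', `universal' and `strongly universal' now have the same meaning as for graphs.

A structure is \defn{plain} if every symbol has arity at least 2 and no tuple has a repeated entry. When working with plain structures, universality refers to the class of plain structures under discussion.

We specify forbidden sets by means of the following observation. Let $\KK$ be a class of graphs, or of plain structures in a given signature, such that everything contained in a member of $\KK$ is in $\KK$. Suppose that every non-member contains a connected non-member with at most $s$ elements. Then $\KK$ is obtained by forbidding the finitely many connected non-members with at most $s$ elements.

\subsection{Computability}
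\label{Computability}

See \cite[Chapter~16]{Rogers67} for background. We take Kleene's normal form as the definition of $\Pi^1_1$. A set $A\subseteq\NN$ is \defn{$\Pi^1_1$} if there is a decidable predicate $D$ on finite sequences of integers such that
\begin{equation}
\label{Normal}
e\notin A\quad\Longleftrightarrow\quad\text{there are }a_1,a_2,\ldots\in\NN\text{ with }D(e,a_1,\dots,a_r)\text{ for all }r\in\NN.
\end{equation}
A $\Pi^1_1$ set is \defn{$\Pi^1_1$-complete} if every $\Pi^1_1$ set is its preimage under some computable function. Such sets exist, and they are neither decidable nor definable in first-order arithmetic. Finite objects are identified with integers in the usual way.

The next lemma is well known; see \cite{CR98}.

\begin{lem}
\label{CountableBranches}
For every $\Pi^1_1$ set $A$ there is a computable sequence $T_1,T_2,\dots$ of binary trees such that $T_e$ has countably many branches if and only if $e\in A$.
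\end{lem}

\begin{proof}
Let $D$ be as in \eqref{Normal}. Let $T_e$ consist of all prefixes of strings
\[0^{a_1}1b_1\;0^{a_2}1b_2\;\cdots\;0^{a_r}1b_r\;0^s,\]
where $r,s\in\NN_0$, $a_1,\dots,a_r\in\NN$, $b_1,\dots,b_r\in\{0,1\}$, and $D(e,a_1,\dots,a_j)$ holds for each $j\in[r]$. Membership is decided by parsing a string from left to right. If $e\in A$, then every branch of $T_e$ is eventually 0. If $e\notin A$, then a sequence $a_1,a_2,\dots$ as in \eqref{Normal} gives a different branch for each choice of $b_1,b_2,\dots$.
\end{proof}

\subsection{Counter Machines}
\label{Machines}

A \defn{counter machine} has finitely many \defn{states}, $k$ \defn{counters}, and finitely many \defn{instructions}. An instruction has a \defn{start state}, an \defn{end state}, and one of the following \defn{operations}, where $j\in[k]$:
\begin{itemize}
\item $\mathsf{inc}_j$ adds 1 to counter $j$;
\item $\mathsf{dec}_j$ subtracts 1 from counter $j$, and requires that this counter is not 0;
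\item $\mathsf{zero}_j$ changes no counter, and requires that counter $j$ is 0;
\item $\mathsf{skip}$ changes no counter.
\end{itemize}
A \defn{configuration} consists of a state and a value in $\NN_0\cup\{\infty\}$ for each counter, with the convention that $\infty\pm1=\infty$. An instruction is \defn{applicable} if the machine is in its start state and the requirement of its operation is met. Executing it performs the operation and moves the machine to the end state. A \defn{run} from a configuration is a finite or infinite sequence of instructions, each of which is applicable after the preceding ones have been executed.

A state is \defn{deterministic} if it is the start state of at most one instruction, or of exactly two instructions whose operations are $\mathsf{dec}_j$ and $\mathsf{zero}_j$ for some $j$. In a deterministic state at most one instruction is applicable. We use the classical fact that every computable function can be computed by a counter machine all of whose states are deterministic~\cite{Minsky67,SS63}.

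\section{From Structures to Graphs}
\label{Reduction}

This section proves Theorem~\ref{Structures}. Tuples are represented by large cliques, and elements by the vertices to which these cliques are attached. Section~\ref{Tame} gives one local condition that keeps these two roles apart. Section~\ref{Coding} treats plain structures, which is all that Theorem~\ref{Trees} needs. The general case follows in Section~\ref{ProofStructures}.

\subsection{Tame Graphs}
\label{Tame}

Fix an integer $m\geq5$. A vertex $v$ of a graph is an \defn{anchor} if it has a neighbour in some $m$-clique that does not include $v$. A graph is \defn{tame} if any two distinct anchors are at distance at least 3. A vertex is \defn{free} if it is not an anchor and is in no $m$-clique.

An anchor of a subgraph of $G$ is an anchor of $G$, so every subgraph of a tame graph is tame. Every graph that is not tame has a connected subgraph on at most $2m+3$ vertices that is not tame. Hence the tame graphs form the class $\Forb(\BB_m)$, for a finite set $\BB_m$ of finite connected graphs that can be computed from $m$.

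\begin{lem}
\label{TameStructure}
In every tame graph:
\begin{enumerate}[(a)]
\item distinct $m$-cliques are disjoint, and no edge joins them;
\item no anchor is in an $m$-clique, no two anchors are adjacent, and every vertex is adjacent to at most one anchor;
\item every anchor has at most $m-2$ neighbours in each $m$-clique.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K$ and $K'$ be distinct $m$-cliques. If they intersect, then any $u\in K\setminus K'$ and $u'\in K'\setminus K$ are anchors with a common neighbour. If they are disjoint and joined by an edge, then both ends of this edge are anchors. Each case contradicts tameness, which proves (a). The first claim in (b) follows from (a), and the other two restate tameness. An anchor with $m-1$ neighbours in an $m$-clique would itself be in an $m$-clique, which proves (c).
\end{proof}

In particular, a vertex of an $m$-clique $K$ has at most one neighbour outside $K$, and any such neighbour is an anchor.

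\subsection{Coding Tuples by Cliques}
\label{Coding}

Fix a signature in which every arity is at least 2. For each symbol $R$ of arity $r$ and each $i\in[r-1]$, choose a power of two $w(R,i)\geq2$, with all these choices distinct. Choose $m$ greater than twice their total, and let
\[w(R,r):=m-w(R,1)-\dots-w(R,r-1).\]
Then all the numbers $w(R,i)$ are distinct and at most $m-2$, and those belonging to any one symbol sum to $m$.

Let $G$ be a tame graph. An $m$-clique $K$ of $G$ \defn{codes} $R(a_1,\dots,a_r)$ if $a_1,\dots,a_r$ are distinct anchors and $a_i$ has exactly $w(R,i)$ neighbours in $K$ for each $i\in[r]$. At most $m$ edges leave $K$, so in this case no other edge leaves $K$. Since the numbers $w(R,i)$ are distinct, $K$ codes at most one tuple. Let $\Sigma(G)$ be the plain structure whose elements are the anchors of $G$, and whose tuples are those coded by some $m$-clique.

Conversely, let $C$ be a finite connected plain structure with at least one tuple. Define a graph $\Gamma(C)$ as follows. Start with the independent set $V(C)$. For each tuple $R(a_1,\dots,a_r)$, add a new $m$-clique, partition it into sets of sizes $w(R,1),\dots,w(R,r)$, and join the $i$-th set to $a_i$. Since $w(R,i)\leq m-2$, these are the only $m$-cliques of $\Gamma(C)$. Thus $\Gamma(C)$ is finite, connected and tame, and $\Sigma(\Gamma(C))=C$.

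\begin{lem}
\label{Transfer}
Let $G$ and $G'$ be tame graphs, and let $C$ be as above.
\begin{enumerate}[(a)]
\item If $G'$ contains $G$, then $\Sigma(G')$ contains $\Sigma(G)$.
\item $G$ contains $\Gamma(C)$ if and only if $\Sigma(G)$ contains $C$.
\end{enumerate}
\end{lem}

\begin{proof}
Say $G$ is a subgraph of $G'$. Every anchor of $G$ is an anchor of $G'$. If $K$ codes a tuple in $G$, then $m$ edges of $G$ leave $K$. So no further edge of $G'$ leaves $K$, and $K$ codes the same tuple in $G'$. This proves (a), and hence the forward implication in (b). For the converse, consider a copy of $C$ in $\Sigma(G)$, and for each of its tuples choose a clique that codes it. These cliques are distinct. By Lemma~\ref{TameStructure} they are pairwise disjoint and include no anchor. Together with the elements of the copy, they form a copy of $\Gamma(C)$.
\end{proof}

The next lemma accommodates all the parts of a tame graph that code nothing. Its treatment of free vertices adapts Henson's construction~\cite{Henson71}. The important point is that a free vertex is adjacent to at most one anchor.

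\begin{lem}
\label{Host}
For every plain structure $M$ there is a tame graph $M^*$ such that $\Sigma(M^*)=M$, and every tame graph $G$ for which $M$ contains $\Sigma(G)$ is isomorphic to an induced subgraph of $M^*$.
\end{lem}

\begin{proof}
Let $W_0$ be the edgeless graph on $V(M)$. For $n\in\NN$, obtain $W_n$ from $W_{n-1}$ as follows. For each finite set $Y\subseteq V(W_{n-1})$ that includes no $(m-1)$-clique and at most one element of $M$, add a new vertex $v_{n,Y}$ with neighbourhood $Y$. Let $W:=\bigcup_nW_n$. Then $W$ has no $m$-clique.

A \defn{pattern} is a partial function $\lambda$ from $[m]$ to $V(M)$ that takes each value at most $m-2$ times. Say $\lambda$ \defn{codes} $R(a_1,\dots,a_r)$ if it takes the value $a_i$ exactly $w(R,i)$ times for each $i\in[r]$. A pattern is \defn{admissible} if it codes a tuple of $M$ or codes nothing. There are countably many patterns. Let $M^*$ be obtained from $W$ by adding, for each admissible pattern $\lambda$, countably infinitely many disjoint $m$-cliques, in each of which the $j$-th vertex is joined to $\lambda(j)$ whenever $\lambda(j)$ is defined.

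Any other $m$-clique of $M^*$ would consist of one element of $M$ and $m-1$ vertices of one added clique, which the definition of a pattern excludes. So the added cliques are the only $m$-cliques. A pattern defined at a single point is admissible, so the anchors of $M^*$ are exactly the elements of $M$. These are pairwise non-adjacent, and no vertex is adjacent to two of them. Hence $M^*$ is tame, and $\Sigma(M^*)=M$.

Now let $G$ be tame and let $\phi$ be an embedding of $\Sigma(G)$ in $M$. We extend $\phi$ from the anchors to all of $G$. Consider an $m$-clique $K=\{z_1,\dots,z_m\}$ of $G$. Let $\lambda(j):=\phi(a)$ whenever $z_j$ is adjacent to an anchor $a$. By Lemma~\ref{TameStructure}, $\lambda$ is a pattern. Any tuple coded by $\lambda$ is the image of a tuple coded by $K$, so $\lambda$ is admissible. Map $K$, in order, onto a clique added for $\lambda$, using different cliques of $M^*$ for different cliques of $G$.

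Let $u_1,u_2,\dots$ be the free vertices of $G$. Suppose that $\phi$ maps the anchors and $u_1,\dots,u_{n-1}$ into $W_{n-1}$, preserving adjacency and non-adjacency. Let $Y$ be the image of the set of neighbours of $u_n$ among these vertices. Then $Y$ includes at most one element of $M$, and so is finite. It includes no $(m-1)$-clique, since $u_n$ is in no $m$-clique. Let $\phi(u_n):=v_{n,Y}$, which maintains the hypothesis.

In $G$, no edge joins an $m$-clique to a free vertex or to another $m$-clique, and the same is true of their images. Hence $\phi$ is an isomorphism from $G$ to an induced subgraph of $M^*$.
\end{proof}

\begin{prop}
\label{PlainReduction}
Let $\CC$ be a set of finite connected plain structures, each with at least one tuple, and let $\FF:=\BB_m\cup\{\Gamma(C):C\in\CC\}$.
\begin{enumerate}[(a)]
\item If $U$ is a universal $\CC$-free plain structure, then $U^*$ is strongly universal for $\Forb(\FF)$.
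\item If $H$ is universal for $\Forb(\FF)$, then $\Sigma(H)$ is a universal $\CC$-free plain structure.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{Transfer}(b), $\Forb(\FF)$ consists of the tame graphs $G$ for which $\Sigma(G)$ is $\CC$-free. So (a) follows from Lemma~\ref{Host}. For (b), let $M$ be a $\CC$-free plain structure. Then $M^*\in\Forb(\FF)$, so $H$ contains $M^*$. By Lemma~\ref{Transfer}(a), the $\CC$-free structure $\Sigma(H)$ contains $\Sigma(M^*)=M$.
\end{proof}

\subsection{Proof of Theorem~\ref{Structures}}
\label{ProofStructures}

If some member of $\CC$ is a single element with no tuple, then only the empty structure is $\CC$-free, and $\FF=\FF'=\emptyset$ will do. Assume otherwise. Then adding isolated elements to a $\CC$-free structure keeps it $\CC$-free, so it suffices to consider infinite structures. We make three effective reductions.

First we reduce strong universality to universality. For each symbol $R$ add a symbol $\overline{R}$ of the same arity. In addition to $\CC$, forbid the presence of both $R(a_1,\dots,a_r)$ and $\overline{R}(a_1,\dots,a_r)$; this takes finitely many connected structures. For an old structure $M$, let $\widehat{M}$ be obtained by interpreting each $\overline{R}$ as the complement of $R$. If $U$ is strongly universal for the old class, then $\widehat{U}$ is universal for the new class. Conversely, let $U'$ be universal for the new class. After the new symbols are discarded, an embedding of $\widehat{M}$ in $U'$ is an induced embedding of $M$. So $U'$ yields a strongly universal structure for the old class.

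Second we remove repeated entries. Introduce a new symbol for each symbol $R$ and each partition of its positions, and use it to list the distinct entries of those $R$-tuples whose equalities follow that partition. This correspondence preserves embeddings and connectedness.

Third we remove the symbols of arity 1. Replace each such symbol $R$ by a symbol $R'$ of arity 2. For a plain structure $M'$ in the new signature, let $\pi(M')$ be the old structure in which $R(a)$ holds whenever $a$ is the tail of an $R'$-arc. The condition that $\pi(M')$ is $\CC$-free is defined by finitely many connected plain structures, by the observation in Section~\ref{Definitions}. For an infinite old structure $M$, let $M^+$ have the arcs $R'(a,b)$ for all $b\neq a$ whenever $R(a)$ holds. Then $\pi(M^+)=M$. If $U$ contains $\pi(M')$, then $U^+$ contains $M'$. If $U'$ contains $M^+$, then $\pi(U')$ contains $M$. So one class has a universal member if and only if the other does.

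The theorem now follows from Proposition~\ref{PlainReduction}. \qed

\section{Forcing a Computation}
\label{Forcing}

This section proves Theorem~\ref{Trees}. Fix a computable sequence $T_1,T_2,\dots$ of binary trees. Section~\ref{TheMachine} describes a single counter machine whose runs follow branches of these trees. Section~\ref{TheClass} defines classes $\KK_1,\KK_2,\dots$ of plain structures that record its runs. Sections~\ref{Uncountable} and~\ref{Countable} show that $\KK_e$ has a universal member exactly when $T_e$ has countably many branches.

\subsection{The Machine}
\label{TheMachine}

Fix a computable bijection $(i,\sigma)\mapsto\langle i,\sigma\rangle$ from pairs, consisting of $i\in\NN$ and a binary string $\sigma$, to $\NN_0$. The machine has $k\geq2$ counters and a special state $q_0$. Exactly two instructions start at $q_0$, both with operation $\mathsf{skip}$. Executing one of them is called \defn{choosing a bit} $b\in\{0,1\}$. Every other state is deterministic. One further $\mathsf{skip}$ instruction is called the \defn{signal}, and is denoted by $*$. After choosing $b$, the machine does the following.
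\begin{enumerate}[(1)]
\item Decrease each of counters $2,\dots,k$ to 0. Then transfer the value of counter 1 to counter 2 and back, one unit at a time.
\item Let $\langle i,\sigma\rangle$ be the value of counter 1. For each $j\in[|\sigma|]\setminus\{i\}$, set counter 2 to $j$ and execute the signal.
\item If $\sigma b\notin T_i$, then stop. Otherwise set counter 1 to $\langle i,\sigma b\rangle$ and return to $q_0$.
\end{enumerate}
Such a machine exists by the fact quoted in Section~\ref{Machines}. The purpose of step (1) is that it never finishes if some counter has value $\infty$.

For $e\in\NN$, a run is \defn{$e$-quiet} if it never executes the signal while counter 2 has value $e$. For a branch $\xi$ of $T_e$, let $\rho_\xi$ be the infinite run that chooses the bits of $\xi$ in order, starting in state $q_0$ with $\langle e,\varepsilon\rangle$ in counter 1 and 0 in the other counters. Here $\varepsilon$ is the empty string. Each run $\rho_\xi$ is $e$-quiet, and $\rho_\xi$ determines $\xi$.

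\begin{lem}
\label{Runs}
If $T_e$ has countably many branches, then there are countably many $e$-quiet runs from each configuration.
\end{lem}

\begin{proof}
Fix a configuration. A run from it is determined by its length and the sequence of bits that it chooses. So countably many runs choose only finitely many bits.

Consider the $e$-quiet runs that choose infinitely many bits. They all agree up to their first visit to $q_0$. At that time every counter is finite, since step (1) is then completed. Let $\langle i,\sigma\rangle$ be the value of counter 1 at that time. If such a run chooses $b_1,b_2,\dots$, then $\sigma b_1b_2\cdots$ is a branch of $T_i$ by step (3). The string held in counter 1 eventually has length at least $e$. Since the run is $e$-quiet, step (2) shows that $i=e$. So these runs correspond to distinct branches of $T_e$.
\end{proof}

\subsection{Valid Steps}
\label{TheClass}

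We use plain structures with the following symbols, all of arity 2: a symbol $S$, symbols $P_0,P_1,\dots,P_k$, and a symbol $N_\iota$ for each instruction $\iota$. A $P_i$-arc is called a \defn{pointer}, and the tail of a pointer is called a \defn{cell}. An $N_\iota$-arc is called a \defn{step} with instruction $\iota$. Informally, the $S$-arcs form number lines and a cell is a configuration. Its $P_0$-pointer marks zero, and its $P_j$-pointer marks the value of counter $j$.

A step $N_\iota(c,c')$ is \defn{valid} if there are pointers $P_i(c,x_i)$ and $P_i(c',x'_i)$, for each $i\in\{0,\dots,k\}$, such that:
\begin{itemize}
\item if $\iota$ has operation $\mathsf{inc}_j$, then $S(x_j,x'_j)$ is an arc and $x'_j\neq x_0$;
\item if $\iota$ has operation $\mathsf{dec}_j$, then $S(x'_j,x_j)$ is an arc and $x_j\neq x_0$;
\item if $\iota$ has operation $\mathsf{zero}_j$, then $x_j=x_0$;
\item $x'_i=x_i$ for each $i\in\{0,\dots,k\}$ such that the operation of $\iota$ is neither $\mathsf{inc}_i$ nor $\mathsf{dec}_i$.
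\end{itemize}
Whether a step is valid depends only on the pointers and $S$-arcs. Embeddings are injective, so they take valid steps to valid steps.

For $e\in\NN$, let $C_e$ be the structure with distinct elements $c,c',x_0,\dots,x_e$ and arcs
\[N_*(c,c'),\quad P_0(c,x_0),\quad P_2(c,x_e),\quad S(x_0,x_1),\;\dots,\;S(x_{e-1},x_e).\]
Let $\KK_e$ be the class of plain structures with the following properties:
\begin{enumerate}[(M1)]
\item Each element is the tail of at most one $S$-arc, the head of at most one $S$-arc, and the tail of at most one $P_i$-arc for each $i$.
\item No cell is the head of a pointer or an end of an $S$-arc.
\item Each element is the tail of at most one valid step. (Steps with different instructions count as different.)
\item If $N_\iota(c,c')$ and $N_{\iota'}(c',c'')$ are valid steps, then the end state of $\iota$ is the start state of $\iota'$.
\item There is no copy of $C_e$.
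\end{enumerate}
A failure of one of (M1)--(M4) is preserved by embeddings, and is witnessed by a connected structure with at most $3(k+2)$ elements. So there is a finite set $\CC_0$ of finite connected plain structures, not depending on $e$, such that $\KK_e$ is the class of $(\CC_0\cup\{C_e\})$-free plain structures.

\begin{lem}
\label{Walks}
Let $M\in\KK_e$. The instructions along any non-trivial directed walk of valid steps in $M$, finite or 1-way infinite, form an $e$-quiet run from some configuration.
\end{lem}

\begin{proof}
Let $\dist(x,y)\in\NN_0\cup\{\infty\}$ be the length of a shortest directed path of $S$-arcs from $x$ to $y$. By (M1), if $S(y,y')$ is an arc and $y'\neq x$, then every such path from $x$ to $y'$ ends with this arc. So in this case
\begin{equation}
\label{Successor}
\dist(x,y')=\dist(x,y)+1.
\end{equation}
Each element $c$ on the walk has a unique pointer $P_i(c,x_i)$ for each $i$. Say that counter $j$ has value $\dist(x_0,x_j)$ at $c$. This value is 0 if and only if $x_j=x_0$. By \eqref{Successor}, every valid step meets the requirement of its operation, and changes the values as that operation prescribes. By (M4), consecutive instructions have matching states. So the instructions form a run.

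Suppose that the walk uses a step $N_*(c,c')$ where counter 2 has value $e$ at $c$. Then there is a path of $e$ $S$-arcs from the head of the $P_0$-pointer of $c$ to the head of its $P_2$-pointer. By (M2), this path avoids $c$ and $c'$. So $M$ contains $C_e$, contradicting (M5).
\end{proof}

\subsection{Uncountably Many Branches}
\label{Uncountable}

For a branch $\xi$ of $T_e$, write $\rho_\xi=(\iota_0,\iota_1,\dots)$. Let $M_\xi$ be the structure with elements $\NN_0\cup\{c_0,c_1,\dots\}$ and the following arcs, for all $n,t\in\NN_0$ and $j\in[k]$:
\[S(n,n+1),\qquad P_0(c_t,0),\qquad P_j(c_t,n_{t,j}),\qquad N_{\iota_t}(c_t,c_{t+1}).\]
Here $n_{t,j}$ is the value of counter $j$ just before $\iota_t$ is executed. Every step of $M_\xi$ is valid, and (M1)--(M4) hold. Since $\rho_\xi$ is $e$-quiet, (M5) holds. So $M_\xi\in\KK_e$.

\begin{lem}
\label{NoUniversal}
If $T_e$ has uncountably many branches, then $\KK_e$ has no universal member.
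\end{lem}

\begin{proof}
Suppose that $U\in\KK_e$, and that $\phi_\xi$ is an embedding of $M_\xi$ in $U$ for each branch $\xi$. Since $U$ is countable, $\phi_\xi(c_0)=\phi_{\xi'}(c_0)$ for some distinct branches $\xi$ and $\xi'$. Both embeddings give an infinite directed walk of valid steps starting at this element. By (M3) there is only one such walk. Hence $\rho_\xi=\rho_{\xi'}$, which is a contradiction.
\end{proof}

\subsection{Countably Many Branches}
\label{Countable}

Throughout this subsection, assume that $T_e$ has countably many branches. A structure is \defn{clean} if it is in $\KK_e$ and all its steps are valid. We first build a host for the clean structures, and then add the invalid steps.

A set $A$ of elements of a structure is \defn{closed} if it includes the head of every arc whose tail is in $A$, and the tail of every $S$-arc whose head is in $A$. We identify a closed set with the substructure that it induces. Unions and intersections of closed sets are closed, and a closed subset of a clean structure is clean. The \defn{closure} of a set is the smallest closed set that includes it. A structure is \defn{finitely generated} if it is the closure of a finite set. A \defn{closed embedding} is an induced embedding whose image is closed.

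Finitely generated clean structures may be infinite. The next lemma is the heart of the proof.

\begin{lem}
\label{CountablyMany}
Up to isomorphism, there are countably many finitely generated clean structures.
\end{lem}

\begin{proof}
Let $A$ be a clean structure that is the closure of a finite set $Y$. Let $c^1,\dots,c^r$ be the cells in $Y$. For $s\in[r]$, let $c^s=c^s_0,c^s_1,\dots$ be the maximal directed walk of steps starting at $c^s$, which is unique by (M3). Let $\rho^s$ be its sequence of instructions, which may be empty.

An \defn{$S$-component} is a connected component of the digraph on $V(A)$ formed by the $S$-arcs. Let $Z$ be the union of the finitely many $S$-components that include a non-cell of $Y$ or the head of a pointer from one of $c^1,\dots,c^r$. By (M2), $Z$ includes no cell, and hence no end of a step. By validity and (M1), the head of the $P_i$-pointer of $c^s_{t+1}$ is determined by that of $c^s_t$ and the instruction between them, and it lies in the same $S$-component. Therefore $Z$ and the cells $c^s_t$ together form a closed set, which must be all of $A$.

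It follows that $A$ is determined, up to isomorphism, by the following three items. We check that each has countably many possibilities.

The first item is the digraph on $Z$, together with a record of which pointers leave $c^1,\dots,c^r$ and where their heads are. By (M1), each $S$-component is a directed cycle or a directed path, where a path may be infinite in either direction or both. So this item is a finite union of digraphs from a countable list, with finitely many marked vertices.

The second item is the list $\rho^1,\dots,\rho^r$. There are countably many configurations. So there are countably many possibilities for each $\rho^s$, by Lemmas~\ref{Runs} and~\ref{Walks}.

The third item is the set of equalities among the cells $c^s_t$. For each $s$, record the least $t$, if any, such that $c^s_t=c^{s'}_{t'}$ for some pair $(s',t')$ that lexicographically precedes $(s,t)$, and record such a pair. By (M3), $c^s_{t+u}=c^{s'}_{t'+u}$ for every $u$ for which either side is defined. So these finitely many integers determine all the equalities.
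\end{proof}

The next lemma is an instance of Fra\"iss\'e's amalgamation construction; see \cite[Section~7.1]{Hodges93}.

\begin{lem}
\label{CleanUniversal}
There is a clean structure $U^\circ$ in which every clean structure has a closed embedding.
\end{lem}

\begin{proof}
The validity of a step is decided inside the closure of its tail, and every failure of (M1)--(M5) occurs inside the closure of one element. Hence:
\begin{equation}
\label{Local}
\text{a structure that is covered by clean closed subsets is clean.}
\end{equation}
Also, by (M1) and (M3), an embedding of a finitely generated clean structure in a clean structure is determined by the images of the generators. So there are countably many such embeddings between any two given structures.

We define clean structures $U_0,U_1,\dots$, each closed in the next. Let $U_0$ be empty. Given $U_n$, consider all triples $(A,B,f)$, where $A$ is a finitely generated closed subset of $U_n$ (possibly empty), $B$ is one of a fixed set of representatives of the finitely generated clean structures, and $f$ is a closed embedding of $A$ in $B$. There are countably many triples, by Lemma~\ref{CountablyMany}. Obtain $U_{n+1}$ by adding a new copy of $B$ for each triple, with $f(a)$ identified with $a$ for each $a\in A$.

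Since $f(A)$ is closed in $B$, every new arc has a new tail, and every new $S$-arc has two new ends. Thus $U_n$ is closed in $U_{n+1}$ and gains no arc. Since $A$ is closed in $U_n$, the same holds for each copy of $B$. By \eqref{Local}, $U_{n+1}$ is clean, and so is $U^\circ:=\bigcup_nU_n$.

Let $M$ be clean. Enumerate its elements, and let $A_n$ be the closure of the first $n$ of them. Suppose that $\phi_n$ is a closed embedding of $A_n$ in $U_n$, starting with the empty map $\phi_0$. Then $\phi_n^{-1}$ is a closed embedding of $\phi_n(A_n)$ in $A_{n+1}$. The copy of $A_{n+1}$ added for the corresponding triple extends $\phi_n$ to a closed embedding $\phi_{n+1}$ of $A_{n+1}$ in $U_{n+1}$. The union of these maps is a closed embedding of $M$ in $U^\circ$.
\end{proof}

\begin{lem}
\label{Universal}
$\KK_e$ has a universal member.
\end{lem}

\begin{proof}
Call an arc $N_\iota(c,c')$ between distinct elements of $U^\circ$ \defn{harmless} if, when it alone is added to $U^\circ$, it is invalid and lies in no copy of $C_e$. Let $U$ be obtained from $U^\circ$ by adding all the harmless arcs. Then $U$ and $U^\circ$ have the same pointers, $S$-arcs and valid steps, so $U$ satisfies (M1)--(M4). Since $C_e$ has only one step, $U$ satisfies (M5). So $U\in\KK_e$.

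Let $M\in\KK_e$. Deleting the invalid steps of $M$ leaves a clean structure, which has a closed embedding $\phi$ in $U^\circ$ by Lemma~\ref{CleanUniversal}. Let $N_\iota(c,c')$ be an invalid step of $M$. Suppose that its image is not harmless. Then the image is valid or lies in a copy of $C_e$. In either case, the pointers and $S$-arcs that witness this lie in the closure of $\{\phi(c),\phi(c')\}$. Since $\phi$ is a closed embedding, they are images of arcs of $M$. So $N_\iota(c,c')$ is valid in $M$ or lies in a copy of $C_e$ in $M$, which is a contradiction. Hence $\phi$ is an embedding of $M$ in $U$.
\end{proof}

\subsection{Proof of Theorem~\ref{Trees}}

Apply Section~\ref{Coding} to the signature of Section~\ref{TheClass}. Let
\[\FF_0:=\BB_m\cup\{\Gamma(C):C\in\CC_0\}\qquad\text{and}\qquad X_e:=\Gamma(C_e).\]
These graphs are finite and connected, $\FF_0$ is finite, and $X_e$ is computable from $e$. Part (a) follows from Lemma~\ref{Universal} and Proposition~\ref{PlainReduction}(a). Part (b) follows from Lemma~\ref{NoUniversal} and Proposition~\ref{PlainReduction}(b). \qed

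\begin{proof}[Proof of Corollary~\ref{Consequences}]
In each part we define one tree $T$, apply the above construction with $T_e:=T$ for all $e$, and forbid $\FF_0\cup\{X_1\}$.

(a) We use a standard tree based on Dekker's true stages~\cite{Dekker54}. Let $f:\NN\to\NN$ be a computable injection whose range is undecidable. Say $s$ is \defn{true at} $t\geq s$ if $f(u)>f(s)$ whenever $s<u\leq t$. Say $s$ is \defn{true} if it is true at every $t\geq s$. There are infinitely many true numbers. Their indicator sequence $\xi$ is not computable: if $s$ is true and $f(s)>x$, then $x$ is in the range of $f$ if and only if $x\in f([s])$.

Let $T$ consist of the strings $\sigma$ such that whenever $\sigma_s=1$, the number $s$ is true at $|\sigma|$, and for each $r<s$ we have $\sigma_r=1$ if and only if $r$ is true at $s$. If $s$ is true, then a number $r<s$ is true if and only if it is true at $s$. So $\xi$ is a branch, and a branch with a 1 in position $s$ agrees with $\xi$ up to position $s$. Thus every branch other than $\xi$ is eventually 0. By Theorem~\ref{Trees}(a), there is a strongly universal graph.

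Suppose that $H$ is a computable universal graph. The tuples of $\Sigma(H)$, and therefore its valid steps, can be enumerated by an algorithm that searches $H$ for the finite subgraphs that code them. By Proposition~\ref{PlainReduction}(b), $\Sigma(H)$ contains $M_\xi$. Start at the image of $c_0$, and repeatedly search for the outgoing valid step, which is unique by (M3). This computes $\rho_\xi$, and hence $\xi$, which is a contradiction.

(b) Let $T$ consist of the strings $\sigma$ such that $\sigma_s=1$ only if there is a proof of a contradiction from ZFC with at most $s$ symbols. If ZFC is consistent, then $T$ has one branch. Otherwise it has uncountably many.
\end{proof}

\section{Characterising Universality}
\label{Characterisation}

This section proves the upper bound in Theorem~\ref{Main}. Let $\FF$ be any set of finite connected graphs. We treat both kinds of universality at once. For universality, read `embeds' as `is isomorphic to a subgraph of'. For strong universality, read it as `is isomorphic to an induced subgraph of'.

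\subsection{Splittings}

For $n\in\NN_0$, an \defn{$n$-rooted graph} $(G,\bar v)$ is a graph $G$ with a sequence $\bar v$ of $n$ distinct vertices. Embeddings of rooted graphs must take the roots to the roots, in order. Two $n$-rooted graphs are \defn{compatible} if both embed in a common $\FF$-free $n$-rooted graph.

A \defn{splitting} is a family $(H_\sigma)$ of finite $\FF$-free $n$-rooted graphs, for some $n$, indexed by all binary strings, such that for each $\sigma$:
\begin{itemize}
\item $H_\sigma$ embeds in both $H_{\sigma0}$ and $H_{\sigma1}$, and
\item $H_{\sigma0}$ and $H_{\sigma1}$ are not compatible.
\end{itemize}

\begin{thm}
\label{Splitting}
There is an $\FF$-free graph in which every $\FF$-free graph embeds if and only if there is no splitting.
\end{thm}

The proof uses two lemmas. Since the members of $\FF$ are finite, the union of an increasing sequence of $\FF$-free graphs is $\FF$-free. The \defn{type} $\tp(G,\bar v)$ of an $\FF$-free $n$-rooted graph is the set of isomorphism classes of finite $n$-rooted graphs that embed in it. Such a set is an \defn{$n$-type}, and is \defn{maximal} if it is not a proper subset of another $n$-type. Any two members of a type embed in a third.

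\begin{lem}
\label{Compactness}
Let $(G_1,\bar v_1)$ and $(G_2,\bar v_2)$ be $\FF$-free $n$-rooted graphs. If every member of $\tp(G_1,\bar v_1)$ is compatible with every member of $\tp(G_2,\bar v_2)$, then $(G_1,\bar v_1)$ and $(G_2,\bar v_2)$ are compatible. In particular, this holds if one type is a subset of the other.
\end{lem}

\begin{proof}
Enumerate the vertices of each $G_i$, and let $G_i^s$ be the rooted subgraph induced by the roots and the first $s$ vertices. Consider the $\FF$-free rooted graphs equipped with embeddings of $G_1^s$ and $G_2^s$ whose images cover all the vertices. For each $s$ there is at least one, and up to isomorphism there are finitely many. Each one for $s+1$ restricts to one for $s$. K\"onig's Lemma gives an increasing sequence with one term for each $s$. Both rooted graphs embed in its union.
\end{proof}

An $\FF$-free graph $G$ is \defn{full} if $\tp(G,\bar v)$ is maximal for every finite sequence $\bar v$ of distinct vertices. These types are then unchanged when $G$ is embedded in another $\FF$-free graph.

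\begin{lem}
\label{Full}
Every $\FF$-free graph embeds in a full graph.
\end{lem}

\begin{proof}
Enumerate the pairs $(\bar v,H)$, where $\bar v$ is a finite sequence of distinct vertices of the given graph, and $H$ is a finite graph with the same number of roots. Treat the pairs in turn. If the current graph embeds in an $\FF$-free graph in which the type of $\bar v$ includes $H$, then replace it by such a graph. Take the union. Repeat this whole procedure countably many times, and let $G$ be the final union.

Suppose that $\tp(G,\bar v)\subseteq\tau$ for some type $\tau$, and let $H\in\tau$. By Lemma~\ref{Compactness}, $G$ embeds in an $\FF$-free graph in which the type of $\bar v$ includes $H$. So a replacement was made when $(\bar v,H)$ was treated, and $H\in\tp(G,\bar v)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Splitting}]
Suppose that $(H_\sigma)$ is a splitting. For each infinite binary sequence $\xi$, let $H_\xi$ be the increasing union of the graphs $H_\sigma$ along $\xi$. Each $H_\xi$ is $\FF$-free. If they all embed in one countable $\FF$-free graph, then two of the embeddings agree on the roots. Let $\sigma$ be the longest common prefix of the two sequences. Then $H_{\sigma0}$ and $H_{\sigma1}$ are compatible, which is a contradiction.

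Now assume that there is no splitting. We first show that for each $n$ there are countably many maximal $n$-types. Suppose not. Call a finite $n$-rooted graph \defn{large} if it is in uncountably many maximal types. Call a maximal $n$-type \defn{good} if all its members are large. There are countably many finite rooted graphs, so all but countably many maximal $n$-types are good. Hence a large graph exists, and each large graph $H$ is in two distinct good types $\tau_0$ and $\tau_1$. By maximality and Lemma~\ref{Compactness}, some $H_0\in\tau_0$ and $H_1\in\tau_1$ are not compatible. Passing to other members of these types, we may assume that $H$ embeds in both $H_0$ and $H_1$. Both are large, so repeating this step produces a splitting, which is a contradiction.

For each maximal type $\tau$ with at least one root, fix an $\FF$-free rooted graph $(G_\tau,\bar v_\tau w_\tau)$ of type $\tau$, where $w_\tau$ is the last root. Let $\tau^-:=\tp(G_\tau,\bar v_\tau)$. This depends only on $\tau$, since it consists of the rooted graphs that embed in a member of $\tau$ whose last root is treated as an ordinary vertex.

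Let $U_0$ be a full graph. Given a full graph $U_i$, consider the countably many pairs $(\bar u,\tau)$ for which $\tau$ is a maximal type and $\tp(U_i,\bar u)=\tau^-$. Treat them in turn. By Lemma~\ref{Compactness}, the current graph embeds in an $\FF$-free graph that has a vertex $u$ for which the type of $\bar uu$ includes $\tau$, and so equals $\tau$. Take the union, and embed it in a full graph $U_{i+1}$. Let $U:=\bigcup_iU_i$. Then $U$ is full, and whenever $\tau$ is maximal and $\tp(U,\bar u)=\tau^-$, some vertex $u$ satisfies $\tp(U,\bar uu)=\tau$.

By Lemma~\ref{Full}, it suffices to embed each full graph $G$ in $U$. Since $\Forb(\FF)$ is closed under countable disjoint unions, the only maximal $0$-type is the set of all finite $\FF$-free graphs. So $G$ and $U$ have the same $0$-type. Let $v_1,v_2,\dots$ be the vertices of $G$. By the above property of $U$, we can successively choose $u_1,u_2,\dots$ so that $\tp(U,u_1\cdots u_n)=\tp(G,v_1\cdots v_n)$ for each $n$. Then $v_n\mapsto u_n$ is an embedding of $G$ in $U$.
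\end{proof}

\subsection{Proof of Theorem~\ref{Main}}

Let $\FF$ be finite. Compatibility of two finite rooted graphs is decidable, since a common host can be restricted to the union of the two images. List the binary strings in order of length, and write a candidate splitting as a sequence $a_1,a_2,\dots$ of codes of finite rooted graphs. This sequence is a splitting if and only if each initial segment passes a test that is decidable given $\FF$. By Theorem~\ref{Splitting} and \eqref{Normal}, both problems are $\Pi^1_1$.

For hardness, let $A$ be a $\Pi^1_1$-complete set. Apply Theorem~\ref{Trees} to the trees given by Lemma~\ref{CountableBranches}. If $e\in A$, then $\Forb(\FF_0\cup\{X_e\})$ has a strongly universal graph, which is also universal. If $e\notin A$, then it has no universal graph, and hence no strongly universal graph. So $e\mapsto\FF_0\cup\{X_e\}$ reduces $A$ to both problems. \qed

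\section{Final Remarks}

Theorem~\ref{Main} leaves several restricted versions of the decision problem open.

\medskip\textbf{One Forbidden Graph:}
The problem is undecidable for a fixed number of forbidden graphs, namely $|\FF_0|+1$. Our method says nothing about a single forbidden graph, where the work of Cherlin and Shelah~\cite{CS07,CS16} suggests that an explicit classification is possible. What is the least number of forbidden graphs for which the problem is undecidable?

\medskip\textbf{Sparse Classes:}
Every graph that we forbid contains $K_m$. So our universal graphs contain all $K_m$-free graphs, and have none of the sparsity properties sought in \cite{HMSTW}. Is the problem decidable when $\FF$ consists of trees? Is it decidable when $\FF$ includes a star, so that $\Forb(\FF)$ has bounded degree? In our construction a number can be the head of infinitely many pointers, and this appears to be essential.

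\medskip\textbf{Local Finiteness:}
Cherlin, Shelah and Shi~\cite{CSS99} also studied the stronger property that the algebraic closure operator of $\Forb(\FF)$ is locally finite, which gives a canonical $\aleph_0$-categorical universal graph. Theorem~\ref{Main} does not settle whether this property is decidable, because in our classes a single element can generate an infinite number line.

\end{document}
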